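\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\gen}{gen}

\title{Summands of the homotopy groups of finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which sequences of abelian groups $(A_n)$ occur as direct summands of the homotopy groups $\pi_n(X)$ of a simply connected finite complex $X$. They are the summands of the cokernels of integer matrices of size $2^{O(n)}$ whose entries can be computed in space $O(n)$, and all of them occur in dimension four. For finite $p$-groups the condition says only that $\log|A_n|$ grows at most exponentially. As a consequence the order of the torsion subgroup of $\pi_n(X)$ is at most doubly exponential in $n$, and this is sharp.
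\end{abstract}

\section{Introduction}

Every sequence of abelian groups $A_2,A_3,\ldots$ is the sequence of homotopy groups of a simply connected CW complex \cite{JHC}. If the complex is required to be finite, then the groups are subject to strong restrictions. By Serre's theorems they are finitely generated, and infinitely many of them are non-zero unless all of them vanish. A list of the sequences that occur is out of reach, since it would have to contain the homotopy groups of spheres. We consider the next best problem: for which sequences is there a simply connected finite complex $X$ such that $A_n$ is a \emph{direct summand} of $\pi_n(X)$ for every $n$? This includes the problem of how large the torsion of $\pi_n(X)$ can be.

The ranks of the groups $\pi_n(X)$ satisfy an asymptotic formula due to Y.~F\'elix, S.~Halperin and J.-C.~Thomas \cite{FHT}. The question whether the torsion subgroups show any regularity is stated in \cite{BH}. Most work on it concerns the number of cyclic summands at a fixed prime $p$. This number grows at most exponentially (\cite{Henn}, \cite{Burk}), and often it does grow exponentially (\cite{HW}, \cite{BH}). Less is known about the orders of the summands; see the discussion by R.~Burklund and A.~Senger in \cite[Appendix A.4]{Burk}. Extending results of M.~Barratt \cite{Barratt}, they bound these orders by $p^{O(n)}$ if the identity of $\Sigma^\infty X$ has finite order. Even then the orders can be unbounded, by the recent counterexamples to Moore's conjecture \cite{HLWY}. For spaces with finite reduced homology the whole group $\pi_n(X)$ is estimated in \cite{CR}. We know of no such estimate for general finite complexes. On the side of examples, the closest results are those of D.~Anick \cite{AnickTors} and L.~Avramov \cite{Avramov}, who found finite complexes with torsion of all orders in their loop space homology. Anick's complex is four-dimensional, and for each $m$ it has a homotopy class of order $m$ in a degree that is linear in $m$. \\

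Our examples come from a construction, given in Section \ref{sec_complex}, which turns a graded bimodule $M$ over a free ring into a complex $X_M$ with cells of dimensions $0$, $2$ and $4$. The bimodule is a direct summand of $\pi_*(X_M)$. For instance, for every prime $p$ we obtain in Example \ref{ex_counter} a complex $X$ with eight $2$-cells and fourteen $4$-cells such that
\[
\Z/p^{\,2^{n-4}} \quad\text{is a direct summand of}\quad \pi_n(X) \qquad\text{for all } n\geq 4 .
\]
This bimodule describes a binary counter. In the same way one can describe any computation that runs on a tape of fixed length.

Let us call a sequence $(A_n)$ \emph{succinct} if $A_n$ is a direct summand of the cokernel of an integer matrix of size $2^{O(n)}$ whose entries can be computed in space $O(n)$ (Definition \ref{def_succinct}). Our main result is that a sequence occurs as a sequence of summands of the homotopy groups of a simply connected finite complex if and only if it is succinct (Theorem \ref{mainthm}). This may be compared with Higman's description of the finitely generated subgroups of finitely presented groups \cite{Higman}.

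Several consequences do not mention computation. For every simply connected finite complex $X$ there is a constant $C$ with
\[
\log|\Tors\pi_n(X)|\leq C^n .
\]
Conversely, every sequence of finite $p$-groups which satisfies a bound of this form occurs, however irregular it is. So at one prime this bound is the only restriction that passes to summands. The same is true as long as the primes in degree $n$ are at most exponential in $n$, and it fails beyond that range. Finally, there is a single four-dimensional complex whose homotopy groups contain those of all simply connected finite complexes, after a linear change of degree.

\paragraph{Organization} Section \ref{sec_prelim} collects the facts about loop spaces that we use. In Section \ref{sec_pres} we define succinct sequences and put their presentations into a normal form. In Section \ref{sec_complex} we construct the complexes $X_M$, and in Section \ref{sec_compare} we show that the homotopy groups of a simply connected finite complex are succinct. The main theorem and its corollaries are in Section \ref{sec_main}. An estimate for the Hurewicz homomorphism is postponed to Section \ref{sec_weight}.

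\section{Preliminaries on loop spaces}\label{sec_prelim}

For an abelian group $A$ we write $\Tors A$ for its torsion subgroup and $\gen(A)$ for its least number of generators. Logarithms have base $2$. Inequalities between power series are meant coefficientwise, and $[x^n]F$ is the coefficient of $x^n$ in $F$.

Let $X$ be a simply connected space. We identify $\pi_{n}(X)$ with $\pi_{n-1}(\Omega X)$ and denote the Hurewicz homomorphism of $\Omega X$ by $h$.

\begin{thm}[\cite{GW}, Chapter X]\label{thm_samelson}
The Samelson product on $\pi_*(\Omega X)$ is bilinear and natural in $X$, and it satisfies
\begin{align*}
[u,[v,w]]&=[[u,v],w]+(-1)^{|u||v|}[v,[u,w]],\\
h[u,v]&=h(u)h(v)-(-1)^{|u||v|}h(v)h(u).
\end{align*}
\end{thm}

Every simply connected finite complex is homotopy equivalent to a finite complex with one $0$-cell and no $1$-cells \cite[Proposition 4C.1]{Hatcher}. For such complexes we have the Adams--Hilton model.

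\begin{thm}[\cite{AH}]\label{thm_AH}
Let $X$ be a CW complex with one $0$-cell and no $1$-cells. Let $\mathcal A(X)$ be the free graded associative ring with one generator of degree $m-1$ for each $m$-cell, $m\geq2$. There are a differential $d$ on $\mathcal A(X)$, which is a derivation, and a ring isomorphism $H_*(\mathcal A(X))\cong H_*(\Omega X)$. Both are compatible with the inclusions of skeleta. The differential of the generator of an $m$-cell represents, up to sign, the Hurewicz image in $H_{m-2}(\Omega X^{(m-1)})$ of its attaching map.
\end{thm}

In particular, for a wedge $X$ of $2$-spheres $H_*(\Omega X)$ is the free associative ring on the Hurewicz images of the spheres.

We will also need rough estimates for Eilenberg--Mac Lane spaces. If $K$ is the realization of a simplicial abelian group, then the bar construction $BK$ has a filtration with quotients $\Sigma^sK^{\wedge s}$, $s\geq1$, which is natural for homomorphisms. We keep track of it by means of the series
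\begin{equation}\label{eq_V}
V_i(x,y)=\frac{x^iy}{1-y(x+x^2+\cdots+x^i)},\qquad\text{which satisfy}\qquad V_{i+1}=\sum_{s\geq1}(xV_i)^s .
\end{equation}

\begin{lemma}\label{lem_EM}
For every cyclic group $A$, every prime $p$ and every $i\geq1$, the mod $p$ Poincar\'e series of $K(A,i)$ is at most $1+x^i/(1-2x)$.
\end{lemma}

\begin{proof}
The reduced series of $K(A,1)$ is at most $x/(1-x)=V_1(x,1)$. By the bar filtration and induction, the reduced series of $K(A,i)$ is at most $V_i(x,1)$. This is at most $x^i/(1-2x)$.
\end{proof}

\section{Some conventions about presentations}\label{sec_pres}

All sequences of groups are indexed by the integers $n\geq2$, and all Turing machines are deterministic.

\begin{definition}\label{def_succinct}
Let $c$ be a positive integer. Suppose that for all $n\geq 2$ and all $u,v\in\{0,1\}^{cn}$ we are given an integer $\mu(u,v)$ with $|\mu(u,v)|<2^{cn}$, and that one Turing machine computes $\mu(u,v)$ from $u$ and $v$ using $O(n)$ tape cells. Let $G_n(\mu)$ be the abelian group with generators $[v]$ and relations
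\[
\sum_{v\in\{0,1\}^{cn}}\mu(u,v)\,[v]=0,\qquad u\in\{0,1\}^{cn}.
\]
A sequence $(A_n)$ is \emph{succinct} if there are such $c$ and $\mu$ for which $A_n$ is isomorphic to a direct summand of $G_n(\mu)$ for all $n$.
\end{definition}

Note that the summands are not required to be computable. In practice we name generators and relations by tuples of $O(n)$ bits. Strings which are not names are treated as free generators and as trivial relations. This only adds a free summand.

\begin{lemma}\label{lem_succinct}
\begin{enumerate}[(i)]
\item The direct sum of two succinct sequences is succinct.
\item If $(A_n)$ is succinct, then there is a constant $C$ such that for all $n$
\begin{equation}\label{eq_size}
\gen(A_n)\leq C^n\qquad\text{and}\qquad\log|\Tors A_n|\leq C^n .
\end{equation}
\item If \eqref{eq_size} holds and every prime factor of $|\Tors A_n|$ is at most $C^n$, then $(A_n)$ is succinct.
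\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we use a block diagonal matrix.

For (ii) put $B=2^{cn}$. The group $G_n(\mu)$ has $B$ generators. If its relation matrix has rank $r$, then $|\Tors G_n(\mu)|$ is the greatest common divisor of the $r\times r$ minors. Hence it is at most $r!\,B^r\leq B^{2B}$.

For (iii) choose an integer $k$ with $2^k\geq C$ and put $B=2^{kn}$. Take generators $x_{a,b,i,j}$ for $1\leq a,b,i\leq B$ and $1\leq j\leq b$, with relations
\[
a\,x_{a,b,i,j}=x_{a,b,i,j+1}\quad(j<b),\qquad a\,x_{a,b,i,b}=0,
\]
and add $B$ free generators. The coefficients can be computed in space $O(n)$, and the group is $\Z^B\oplus\bigoplus_{a,b\leq B}(\Z/a^b)^B$. Now $A_n$ is a sum of groups $\Z$ and $\Z/p^b$ with $p,b\leq B$, each of which occurs at most $B$ times.
\end{proof}

The relations in Definition \ref{def_succinct} can be exponentially long. We shorten them by introducing their partial sums as new generators.

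\begin{lemma}\label{lem_three}
Let $(A_n)$ be succinct. There are a finite alphabet $\Lambda$ and maps $f_1,f_2,f_3$ from non-empty words in $\Lambda$ to words of the same length, computable in linear space, such that for every $\ell\geq1$ the group $A_{\ell+2}$ is a direct summand of the abelian group
\[
P_\ell=\big\langle\,[w],\ w\in\Lambda^\ell\ \big|\ [f_1(w)]+[f_2(w)]=[f_3(w)],\ w\in\Lambda^\ell\,\big\rangle .
\]
\end{lemma}

\begin{proof}
Let $c$ and $\mu$ be as in the definition. Put $n=\ell+2$ and $B=2^{cn}$, and identify $\{0,1\}^{cn}$ with $\{0,\ldots,B-1\}$. Take generators $o$, $[v]$ and $y_{u,t}$ for $0\leq u,v<B$ and $0\leq t\leq B^2$. Impose the relations
\[
o+o=o,\qquad y_{u,0}+o=o,\qquad y_{u,B^2}+o=o,
\]
and for $t=vB+j$ with $0\leq v,j<B$ the relation
\[
\begin{cases}
y_{u,t}+[v]=y_{u,t+1}&\text{if } j<\mu(u,v),\\
y_{u,t+1}+[v]=y_{u,t}&\text{if } j<-\mu(u,v),\\
y_{u,t}+o=y_{u,t+1}&\text{otherwise.}
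\end{cases}
\]
Eliminating $o$ and the $y_{u,t}$ gives back the presentation of $G_n(\mu)$.

These generators and relations are named by $Kn\leq 3K\ell$ bits, for some constant $K$. So they are named by words of length $\ell$ in the alphabet $\Lambda=\{0,1\}^{3K}$. If $w$ names a relation, let $f_1(w),f_2(w),f_3(w)$ be the names of its three terms. Otherwise let all three be the name of $o$. These maps are computable in linear space, and $P_\ell$ is the sum of $G_n(\mu)$ and a free abelian group.
\end{proof}

Next we fix a form for the machines that compute the $f_i$. By using several tracks and a large alphabet, any computation in linear space can be carried out on the cells that hold the input, provided the first and the last of them are marked. We therefore take a tape alphabet $\Gamma$ whose letters consist of a symbol from a finite set $\Gamma_0\supseteq\Lambda$ and of two optional marks, `first' and `last'. A non-empty word in $\Gamma$ is \emph{proper} if the mark `first' is on its first letter and on no other, and the mark `last' is on its last letter and on no other. For $w\in\Lambda^\ell$ let $\widehat w$ be the proper word with symbols $w$. We choose a retraction $\Gamma_0\to\Lambda$ and denote by $\rho\colon\Gamma^\ell\to\Lambda^\ell$ the map that forgets the marks and applies this retraction.

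\begin{lemma}\label{lem_machine}
For a suitable $\Gamma_0$ there is a one-tape Turing machine with alphabet $\Gamma$ and with distinguished states $s_1,s_2,s_3,z$ which has the following properties.
\begin{enumerate}[(i)]
\item No instruction changes a mark, and no instruction applies in state $z$.
\item If it is started in state $s_i$ on any cell of any proper word $t$, then it never leaves that word, and it reaches state $z$ on the first cell of the word $\widehat{f_i(\rho t)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An instruction may move the head to the left, move it to the right or leave it in place. From state $s_i$ the machine walks to the last cell. It then walks to the first cell and replaces each symbol by its image in $\Lambda$. The tape now holds $\widehat{\rho t}$. The machine computes $f_i$ on these cells, returns to the first cell and enters state $z$. Apart from $z$, the three programs use disjoint sets of states.
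\end{proof}

\section{The cell complex of a bimodule}\label{sec_complex}

Let $\Gamma$ and $Q$ be finite sets and let $T=\Z\langle\Gamma\rangle$ be the free associative ring on $\Gamma$. The free $T$-bimodule on $Q$ has a $\Z$-basis which consists of the expressions $uqv$, where $q\in Q$ and $u,v$ are words in $\Gamma$. We call them \emph{configurations} and grade them by the length of $uv$.

\begin{definition}
A \emph{linearly presented bimodule} is the quotient $M=\bigoplus_{\ell\geq0}M_\ell$ of such a free bimodule by the sub-bimodule generated by finitely many elements of the form
\begin{equation}\label{eq_relation}
r=\sum_{x\in\Gamma,\,q\in Q}\big(\alpha_{x,q}\,xq+\beta_{x,q}\,qx\big),\qquad \alpha_{x,q},\beta_{x,q}\in\Z .
\end{equation}
\end{definition}

To such a presentation we associate a complex $X_M$. Its $2$-skeleton $S$ is a wedge of $2$-spheres, two for each $x\in\Gamma$ and one for each $q\in Q$. We denote their classes in $\pi_1(\Omega S)$ by $a_x$, $b_x$ and $q$. We attach $4$-cells along the following elements of $\pi_2(\Omega S)=\pi_3(S)$: the products $[a_x,b_y]$ for all $x,y\in\Gamma$, and for each relation \eqref{eq_relation} the element
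\[
\tilde r=\sum_{x,q}\big(\alpha_{x,q}[a_x,q]+\beta_{x,q}[q,b_x]\big).
\]
The use of four-dimensional complexes to impose quadratic relations in loop space homology is classical; see \cite{Lemaire} and \cite{AnickTors}.

\begin{proposition}\label{prop_bimodule}
For every $\ell\geq0$ the group $M_\ell$ is a direct summand of $\pi_{\ell+2}(X_M)$.
\end{proposition}

\begin{proof}
Let $L=\pi_*(\Omega X_M)$. For $g\in L$ and $x\in\Gamma$ we put $xg=[a_x,g]$ and $gx=[g,b_x]$. Since $[a_x,b_y]=0$ in $L$, Theorem \ref{thm_samelson} gives
\[
[a_x,[g,b_y]]=[[a_x,g],b_y].
\]
Hence $L$ is a $T$-bimodule. The elements $\tilde r$ vanish in $L$, so there is a map of bimodules $\iota\colon M\to L$ with $\iota(q)=q$. It sends $M_\ell$ to $\pi_{\ell+1}(\Omega X_M)$. We construct a left inverse.

We use the names $a_x,b_x,q$ also for the generators of degree one of $\mathcal A(X_M)$. Consider the graded group $\Z\oplus M$, with $1\in\Z$ in degree $0$ and $M_\ell$ in degree $\ell+1$. We let $\mathcal A(X_M)$ act on it as follows. The generators of degree three act by zero, and for $m\in M_\ell$ we put
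\begin{align*}
a_x\cdot1&=0, & b_x\cdot1&=0, & q\cdot1&=q,\\
a_x\cdot m&=xm, & b_x\cdot m&=(-1)^\ell mx, & q\cdot m&=0 .
\end{align*}
Up to sign, the differentials of the generators of degree three are the elements $a_xb_y+b_ya_x$ and
\[
h(\tilde r)=\sum_{x,q}\big(\alpha_{x,q}(a_xq+qa_x)+\beta_{x,q}(qb_x+b_xq)\big).
\]
The former kill $1$ and send $m$ to $(-1)^\ell xmy+(-1)^{\ell+1}xmy=0$. The latter kill $M$ and send $1$ to $r$, which is zero in $M$. Every boundary lies in the two-sided ideal generated by these differentials. Therefore boundaries act by zero, and we obtain an action of the ring $H_*(\Omega X_M)$.

For $g\in\pi_{\ell+1}(\Omega X_M)$ we define $\varepsilon(g)=h(g)\cdot1\in M_\ell$. Then $\varepsilon(q)=q$. Since $a_x$ and $b_x$ kill $1$, Theorem \ref{thm_samelson} shows that
\[
\varepsilon[a_x,g]=a_x\cdot\varepsilon(g)=x\,\varepsilon(g),\qquad
\varepsilon[g,b_x]=(-1)^{\ell}\,b_x\cdot\varepsilon(g)=\varepsilon(g)\,x .
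\]
Thus $\varepsilon\colon L\to M$ is a map of bimodules, and $\varepsilon\iota$ is the identity.
\end{proof}

\begin{example}\label{ex_counter}
Let $p$ be a prime, $\Gamma=\{\mathtt0,\mathtt1,\#\}$ and $Q=\{q,s\}$. Let $M$ be given by the five relations
\[
\mathtt1q=q\mathtt0,\qquad \mathtt0q=\mathtt1s,\qquad s\mathtt0=\mathtt0s,\qquad p\cdot s\#=q\#,\qquad \#q=0 .
\]
Fix $m\geq0$. For $0\leq k<2^m$ let $w_k$ be the binary expansion of $k$ with $m$ digits, and put $y_k=\#w_ks\#$ and $z_k=\#w_kq\#$. We read the first three relations from left to right as rewriting rules. They turn $z_k$ into $y_{k+1}$ if $k<2^m-1$, and they turn $z_{2^m-1}$ into $\#qw_0\#$, which is zero in $M$. Since $z_k=py_k$, we get $p^{2^m}y_0=0$.

At most one rule applies to any configuration, and none applies to $y_k$. Send a configuration of length $m+2$ to $p^k\in\Z/p^{2^m}$ if the rules turn it into $y_k$, and to zero otherwise. This respects all five relations and sends $y_0$ to $1$. Hence $\Z/p^{2^m}$ is a summand of $M_{m+2}$, and so of $\pi_{m+4}(X_M)$. The complex $X_M$ has $8$ cells of dimension two and $9+5$ cells of dimension four.
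\end{example}

The general case works in the same way. We write the instructions of a machine as relations, following Post \cite{Post}. Other encodings of computational problems in rational loop space homology were given by Anick in \cite{AnickDio} and \cite{AnickHard}.

\begin{proposition}\label{prop_simulation}
For every succinct sequence $(A_n)$ there is a linearly presented bimodule $M$ such that $A_{\ell+2}$ is a direct summand of $M_\ell$ for all $\ell\geq1$.
\end{proposition}

\begin{proof}
Take the groups $P_\ell$ of Lemma \ref{lem_three} and the machine of Lemma \ref{lem_machine}. Let $Q$ consist of the states $q$ of the machine and of a second copy $\bar q$ of each state. In a configuration $uqv$ we think of the head as reading the first letter of $v$. An instruction which in state $q$ replaces $x$ by $x'$ and enters state $q'$ gives the rewriting rule
\[
qx\to x'q',\qquad qx\to q'x'\qquad\text{or}\qquad qx\to\overline{q'}\,x',
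\]
according to whether the head moves right, stays or moves left. We add the rules $y\bar q\to qy$ for all states $q$ and all $y\in\Gamma$. At most one rule applies to any configuration, and repeated rewriting follows the run of the machine.

The relations of $M$ are the differences of the two sides of each rule, together with the elements
\begin{equation}\label{eq_three}
s_1x+s_2x-s_3x,\qquad x\in\Gamma .
\end{equation}
All of them have the form \eqref{eq_relation}. It suffices to show that $P_\ell$ is a retract of $M_\ell$.

By Lemma \ref{lem_machine}(ii) we have $s_i\widehat w=z\widehat{f_i(w)}$ in $M$ for all $w\in\Lambda^\ell$. Together with \eqref{eq_three} this shows that $\psi[w]=z\widehat w$ defines a homomorphism $\psi\colon P_\ell\to M_\ell$.

In the other direction, let $\varphi$ send a configuration of length $\ell$ to $[w]$ if it is rewritten to $z\widehat w$ in finitely many steps, possibly none, and to zero if there is no such $w$. No rule applies to $z\widehat w$, so $w$ is unique, and a configuration has the same value as its successor. It remains to consider the elements
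\[
us_1xv+us_2xv-us_3xv .
\]
If the word $uxv$ is not proper, then all three terms have value zero, because rewriting does not change the marks. If it is proper and $w=\rho(uxv)$, then by Lemma \ref{lem_machine}(ii) the value is $[f_1(w)]+[f_2(w)]-[f_3(w)]=0$. So $\varphi$ defines a homomorphism $M_\ell\to P_\ell$, and $\varphi\psi$ is the identity.
\end{proof}

\section{Comparison of homotopy and homology}\label{sec_compare}

Throughout this section $X$ is a simply connected finite complex. We first treat the homology of $\Omega X$ and then pass to the homotopy groups.

\begin{proposition}\label{prop_homology}
The sequence $(H_{n-1}(\Omega X))$ is succinct.
\end{proposition}

\begin{proof}
We may assume that Theorem \ref{thm_AH} applies to $X$. The ring $\mathcal A=\mathcal A(X)$ has finitely many generators, all of positive degree. So $\mathcal A_n$ and $\mathcal A_{n-1}$ have bases which consist of words of length at most $n$ in a fixed alphabet. The differential of a word $u$ is the signed sum, over the letters of $u$, of the results of replacing that letter by its differential. The differentials of the letters form a fixed finite list. Hence the coefficient of a word $v$ in $du$ has absolute value $O(n)$ and can be computed in space $O(n)$.

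It follows that the groups $\mathcal A_{n-1}/d\mathcal A_n$ form a succinct sequence. The subgroup $H_{n-1}(\mathcal A)$ is a direct summand, since the quotient by it embeds in the free abelian group $\mathcal A_{n-2}$.
\end{proof}

At a fixed prime the next statement is due to Henn \cite{Henn}. We need one constant that works for all primes, so we give a direct proof.

\begin{proposition}\label{prop_rank}
There is a constant $C$ such that $\gen(\pi_n(X))\leq C^n$ for all $n$.
\end{proposition}

\begin{proof}
Write $\pi_n=\pi_n(X)$ and $g_n=\gen(\pi_n)$. Then $\pi_n$ is a sum of $g_n$ cyclic groups, and $g_n=\dim\pi_n\otimes\F_p$ for some prime $p$ which depends on $n$. Let $X_n$ be the $(n-1)$-connected cover of $X$, so that $\pi_n\otimes\F_p=H_n(X_n;\F_p)$. We have $X_2=X$ and fibrations
\[
K(\pi_i,i-1)\longrightarrow X_{i+1}\longrightarrow X_i .
\]
Let $N$ be the number of cells of $X$, and put $u=1/(1-2x)$ and $F=u^{2N}$. At every prime the Poincar\'e series of $X$ and of $K(\pi_2,1)$ are both at most $u^N$. For $n\geq3$ put $S_n=\sum_{i=3}^{n-1}g_ix^{i-2}$. The Serre spectral sequences and Lemma \ref{lem_EM} give
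\begin{align*}
g_n&\leq[x^n]\,F\prod_{i=3}^{n-1}(1+x^{i-1}u)^{g_i}\ \leq\ [x^n]\,\frac{F}{1-xuS_n}\\
&=[x^n]\Big(F+Fu\cdot xS_n+\frac{Fu^2x^2S_n^2}{1-xuS_n}\Big).
\end{align*}
The polynomial $xS_n$ has degree at most $n-2$. So only the terms of $Fu$ of degree at least two contribute to the second summand. Let a subscript $\geq j$ denote the sum of the terms of degree at least $j$, and define
\[
\Phi(x,y)=\frac{F_{\geq3}}{x^2}+\frac{(Fu)_{\geq2}}{x}\,y+\frac{Fu^2y^2}{1-xuy}.
\]
We have shown that $g_n\leq[x^{n-2}]\,\Phi(x,S_n)$. The series $\Phi$ has non-negative coefficients and $S_i\leq S_n$ for $i\leq n$. Therefore
\[
S_{n+1}\leq\Phi(x,S_n)\qquad\text{for all } n\geq3 .
\]
The series $\Phi(x,1/2)$ converges for small $x$ and has constant term $1/4$. Choose $x_0>0$ with $\Phi(x_0,1/2)\leq1/2$. Starting from $S_3=0$ we get $S_n(x_0)\leq1/2$ for all $n$ by induction. Thus $g_n\leq x_0^{2-n}$ for $n\geq3$.
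\end{proof}

We now combine these two results with a bound for the kernel of the Hurewicz homomorphism. Soul\'e used a similar combination to estimate the torsion in the $K$-groups of $\Z$ \cite{Soule}.

\begin{proposition}\label{prop_homotopy}
The sequence $(\pi_n(X))$ is succinct.
\end{proposition}

\begin{proof}
Write $\pi_n=\pi_{n-1}(\Omega X)$ and $H=H_{n-1}(\Omega X)$. By Proposition \ref{prop_weight} there is a homomorphism $\theta\colon H\to\pi_n$ such that $\theta h$ is multiplication by a positive integer $e=e_{n-1}$. This integer has no prime factor greater than $n$, and $\log e\leq n\,3^{n+2}$.

We decompose $\pi_n=A_n\oplus A'_n$, where $A'_n$ is the sum of the $p$-primary torsion subgroups for $p>n$. Multiplication by $e$ is invertible on $A'_n$. Hence $A'_n$ is a direct summand of $H$, and $(A'_n)$ is succinct by Proposition \ref{prop_homology}.

The kernel of $h$ is killed by $e$, so its order is at most $e^{\gen(\pi_n)}$. It follows that
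\[
\log|\Tors\pi_n|\leq\gen(\pi_n)\log e+\log|\Tors H| .
\]
The right hand side is at most exponential in $n$, by Propositions \ref{prop_homology} and \ref{prop_rank} and Lemma \ref{lem_succinct}(ii). So $(A_n)$ satisfies \eqref{eq_size}, and the primes dividing $|\Tors A_n|$ are at most $n$. Parts (iii) and (i) of Lemma \ref{lem_succinct} finish the proof.
\end{proof}

\section{The homotopy groups and their summands}\label{sec_main}

\begin{thm}\label{mainthm}
For a sequence $(A_n)_{n\geq2}$ of abelian groups the following are equivalent.
\begin{enumerate}[(i)]
\item There is a simply connected finite complex $X$ such that $A_n$ is isomorphic to a direct summand of $\pi_n(X)$ for all $n\geq2$.
\item There is such a complex of dimension at most four.
\item The sequence is succinct.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (ii) implies (i), and (i) implies (iii) by Proposition \ref{prop_homotopy}. Assume (iii). Propositions \ref{prop_simulation} and \ref{prop_bimodule} give a simply connected finite complex $X_M$ of dimension four such that $A_n$ is a summand of $\pi_n(X_M)$ for $n\geq3$. The group $A_2$ is finitely generated, so it is $\pi_2$ of a simply connected finite Moore space of dimension at most three. The wedge of the two complexes retracts onto each of them, and hence satisfies (ii).
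\end{proof}

We say that a sequence \emph{occurs} if it satisfies these conditions.

\begin{remark}
The dimension cannot be lowered. A simply connected finite complex of dimension at most three is $p$-locally a wedge of spheres for almost all $p$. For these primes it has no $p$-torsion in $\pi_n$ for $n<2p$, by the theorems of Hilton and Serre. So it does not realize the succinct sequence $A_n=\Z/n$.
\end{remark}

\begin{corollary}\label{cor_size}
For every simply connected finite complex $X$ there is a constant $C$ such that $|\Tors\pi_n(X)|\leq2^{C^n}$ for all $n$. Conversely, for every prime $p$ and every positive integer $C$ there is such a complex for which $\Z/p^{C^n}$ is a summand of $\pi_n(X)$ for all $n\geq2$.
\end{corollary}

\begin{corollary}\label{cor_small}
Let $(A_n)$ be a sequence of finitely generated abelian groups, and suppose that the prime factors of $|\Tors A_n|$ are at most $c^n$ for some constant $c$. Then $(A_n)$ occurs if and only if $\gen(A_n)$ and $\log|\Tors A_n|$ grow at most exponentially. In particular, a sequence of finite $p$-groups occurs if and only if $\log|A_n|$ grows at most exponentially.
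\end{corollary}

\begin{proof}
Both corollaries follow from Theorem \ref{mainthm} and Lemma \ref{lem_succinct}.
\end{proof}

The range of primes in Corollary \ref{cor_small} cannot be enlarged.

\begin{corollary}\label{cor_primes}
Let $b_n\geq2$ be integers. The sequence $(\Z/q_n)$ occurs for every choice of primes $q_n\leq b_n$ if and only if $b_n$ grows at most exponentially.
\end{corollary}

\begin{proof}
One direction follows from Corollary \ref{cor_small}. For the other, suppose that $b_n^{1/n}$ is unbounded. By Chebyshev's estimate the number of primes up to $b_n$ then has no exponential bound either. Let $X_1,X_2,\ldots$ represent the countably many homotopy types of simply connected finite complexes. By Corollary \ref{cor_size} there are constants $C_j$ such that at most $C_j^n$ primes divide $|\Tors\pi_n(X_j)|$. So we can choose $n_1<n_2<\cdots$ and primes $q_{n_j}\leq b_{n_j}$ which do not divide $|\Tors\pi_{n_j}(X_j)|$. We put $q_n=2$ for all other $n$. No $X_j$ realizes this sequence.
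\end{proof}

If we ask for subgroups and allow a polynomial change of degree, then the condition at large primes can be expressed by a single sequence of integers.

\begin{corollary}\label{cor_pspace}
For a sequence $(A_n)$ of abelian groups the following are equivalent.
\begin{enumerate}[(i)]
\item There are a simply connected finite complex $X$ and an integer $k\geq1$ such that $A_n$ embeds in $\pi_{n^k}(X)$ for all $n\geq2$.
\item There is an integer $k\geq 1$ such that $\gen(A_n)\leq2^{n^k}$ and $\Tors A_n$ is killed by a positive integer $D_n$ with at most $2^{n^k}$ binary digits, where the $i$-th digit of $D_n$ can be computed from $n$ and $i$ in space polynomial in $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (i). Then $A_n$ embeds in $G_{n^k}(\mu)$ for some $\mu$, which bounds $\gen(A_n)$. Let $R$ be the relation matrix of this group and $r$ its rank. Let $D_n$ be the sum of the squares of the $r\times r$ minors of $R$, or $1$ if $r=0$. This is a positive multiple of $|\Tors G_{n^k}(\mu)|$ with $2^{O(n^k)}$ digits. By the Cauchy--Binet formula it is, up to sign, the lowest non-zero coefficient of the characteristic polynomial of $RR^{T}$. The characteristic polynomial of an integer matrix can be computed with a work space that is polylogarithmic in the length of the input (\cite{Berk}, \cite{Borodin}). We recompute the entries of $RR^T$ whenever they are needed. This gives (ii), with a larger $k$.

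Assume (ii), and let $\delta_0,\ldots,\delta_{L-1}$ be the digits of $D_n$, where $L=2^{n^k}$. The group $\Z/D_n$ has generators $x_0,\ldots,x_{L-1}$ and relations $2x_i=x_{i+1}$ for $i<L-1$ and $\sum_i\delta_ix_i=0$. Hence, for $k'$ large enough, the sequence which is $(\Z\oplus\Z/D_n)^L$ in degree $n^{k'}$ and zero in all other degrees is succinct. Since $A_n$ embeds in this group, Theorem \ref{mainthm} gives (i).
\end{proof}

\begin{corollary}\label{cor_universal}
There is a simply connected finite complex $U$ of dimension four with the following property. For every simply connected finite complex $X$ there is an integer $a$ such that $\pi_n(X)$ is a direct summand of $\pi_m(U)$ whenever $n\geq2$ and $m\geq an$.
\end{corollary}

\begin{proof}
Fix a universal Turing machine which simulates the $j$-th machine with a loss of space by a factor that depends only on $j$. For positive integers $j,c,n$ with $j\leq m$ and $cn\leq m$ we define a matrix indexed by $u,v\in\{0,1\}^{cn}$ as follows. We simulate the $j$-th machine on $(u,v)$ within $m$ cells and take its output as the entry. We take zero instead if the simulation needs more space, does not halt, or does not return an integer of absolute value less than $2^m$. Failure to halt is detected by a counter with $O(m)$ bits.

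Let $A_m$ be the sum of the cokernels of all these matrices. The sequence $(A_m)$ is succinct, and we let $U$ realize it. For every $\mu$ as in Definition \ref{def_succinct} there is an integer $a$ such that $G_n(\mu)$ is one of the summands of $A_m$ whenever $m\geq an$. Now we apply Proposition \ref{prop_homotopy}.
\end{proof}

\section{Weight argument}\label{sec_weight}

It remains to prove the estimate that was used in Proposition \ref{prop_homotopy}. The Postnikov invariants of an $H$-space of finite type are known to have finite order \cite{AC}. Universal bounds for these orders are given in \cite{APT} in a range of degrees, and stable bounds are given in \cite{Mathew}. We need a bound in all degrees, but a crude one is enough. We obtain it from the eigenvalues of the power maps, as one does in rational homotopy theory.

\begin{proposition}\label{prop_weight}
For every $m\geq1$ there is a positive integer $e_m$ with the following properties. It has no prime factor greater than $m+1$, and $\log e_m\leq(m+1)3^{m+3}$. For every connected $H$-space $Y$ with finitely generated homotopy groups there is a homomorphism $\theta\colon H_m(Y)\to\pi_m(Y)$ such that $\theta h$ is multiplication by $e_m$.
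\end{proposition}

\begin{proof}
Fix an integer $k\geq2$. Let $W=\sum w_{s,j}x^sy^j$ be a series with non-negative integer coefficients, finitely many of which are non-zero for each $s$. We say that $W$ \emph{bounds} a space $Z$ with a pointed self-map $f$ if
\[
\prod_j(f^*-k^j)^{w_{s,j}}=0\quad\text{on }H^s(Z;G)
\]
for every $s$ and every abelian group $G$. Using reduced cohomology we define \emph{reduced bounds} in the same way. Note that a polynomial which kills an endomorphism also kills it on every invariant subquotient, and that such polynomials multiply in extensions.

First we show that bounds are multiplicative. Suppose that $W$ bounds $(Z,f)$ and that $\phi$ is an endomorphism of $G$ with $\prod_i(\phi-k^i)^{g_i}=0$. Then $G$ has a finite invariant filtration with $g_i$ quotients on which $\phi$ acts as $k^i$, for each $i$. With coefficients in such a quotient the map $\phi_*f^*$ equals $k^if^*$. The long exact coefficient sequences therefore give
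\[
\prod_{i,j}(\phi_*f^*-k^{i+j})^{g_iw_{s,j}}=0\quad\text{on }H^s(Z;G).
\]
We apply this to the Serre spectral sequence of a fibration $F\to E\to B$ with a pointed self-map, where $B$ is connected and $\pi_1(B)$ acts trivially on the cohomology of $F$. Its $E_2$-term is $H^s(B;H^t(F;G))$. So the product of a bound for $B$ and a bound for $F$ is a bound for $E$. In the same way, the spectral sequence
\[
\widetilde H^s(Z;\widetilde H^t(Z';G))\Longrightarrow\widetilde H^{s+t}(Z\wedge Z';G)
\]
shows that reduced bounds multiply under smash products.

Next we consider Eilenberg--Mac Lane spaces, with the self-map that induces multiplication by $k$ on the homotopy group. This map is unique up to homotopy. If $A$ is free of finite rank, then it acts as $k^s$ on $H^s(K(A,1);G)=\operatorname{Hom}(\bigwedge^sA,G)$. So the series $V_1=xy/(1-xy)$ of \eqref{eq_V} is a reduced bound for $K(A,1)$. By the bar filtration and induction, $V_i$ is a reduced bound for $K(A,i)$. Only finitely many quotients of that filtration contribute in each degree. For a general finitely generated group $A$ we choose a free resolution $0\to A_1\to A_0\to A\to0$ of finite rank. The Dold--Kan correspondence gives a fibration of simplicial abelian groups
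\[
K(A_0,i)\longrightarrow K(A,i)\longrightarrow K(A_1,i+1).
\]
Hence $(1+V_i)(1+V_{i+1})$ bounds $K(A,i)$. This bound does not depend on $A$.

Now let $f$ be a $k$-th power map of $Y$. It induces multiplication by $k$ on all homotopy groups, and it acts on the functorial Postnikov tower $(Y_i)$ of $Y$. Since $\pi_1(Y)$ acts trivially on the homotopy groups, the previous two steps apply to the fibrations of this tower. We conclude that $Y_{m-1}$ is bounded by
\[
W=\prod_{i=1}^m(1+V_i)^2=\sum_{s,j} w_{s,j}x^sy^j .
\]
Every monomial $x^sy^j$ of $V_i$ has $1\leq j\leq s$, and it has $j=1$ only if $s=i$. Therefore $w_{m+1,j}=0$ unless $2\leq j\leq m+1$. Moreover $V_i(1/3,1)\leq2\cdot3^{-i}$, so that $W(1/3,1)\leq\exp(2)<9$ and
\[
\sum_jw_{m+1,j}\leq3^{m+3}.
\]

Let $\kappa\in H^{m+1}(Y_{m-1};\pi_m(Y))$ be the Postnikov invariant. By naturality $f^*\kappa=k\kappa$. Hence $\kappa$ is killed by the positive integer
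\[
E(k)=\prod_{j=2}^{m+1}(k^j-k)^{w_{m+1,j}} .
\]
This holds for every $k\geq2$, and the exponents depend only on $m$. Let $e_m$ be the greatest common divisor of all the $E(k)$. Then $e_m\kappa=0$ and $\log e_m\leq\log E(2)\leq(m+1)3^{m+3}$. If $p>m+1$ is prime and $k$ is a primitive root modulo $p$, then $p$ does not divide $k(k^{j-1}-1)$ for $2\leq j\leq m+1$. So $p$ does not divide $e_m$.

Finally, $\kappa$ is up to sign the transgression of the fundamental class of the fibre of $Y_m\to Y_{m-1}$. Since $e_m\kappa=0$, the $e_m$-fold multiple of the fundamental class is the restriction of a class in $H^m(Y_m;\pi_m(Y))$. We pull this class back to $Y$ and evaluate it on homology. This gives the homomorphism $\theta$.
\end{proof}

\end{document}
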